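# Central values of level one eigenforms over an arbitrary totally real field

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every totally real field $F$, we show that an explicit positive proportion of the level one eigenforms of large weight divisible by $4$ have non-zero central $L$-value after base change to $F$. The number of exceptions in each weight is bounded, unless the Galois closure of $F$ contains one of an explicit list of real cyclotomic fields. Nothing is assumed about the Galois group. Along the way we prove the $p$-parity conjecture for a class of CM forms twisted by arbitrary even orthogonal Artin representations.

## 1. Introduction

Let $f\in S_k(\mathrm{SL}_2(\mathbb Z))$ be a normalised eigenform and let $F$ be a totally real field. By a theorem of Dieulefait [Di], $f$ has a base change $f_F$. If $4\mid k$, no root number forces $L(\tfrac12,f_F)$ to vanish, and the minimalist philosophy predicts that it is non-zero for almost all $f$. These $L$-functions have degree $2[F:\mathbb Q]$, while the family has only about $k/12$ members, so the prediction lies far outside the range of moment methods. We approach it by $p$-adic deformation.

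### 1.1. The results

For $F/\mathbb Q$ Galois and totally real, let $w(F)$ be the largest $n$ such that $\mathrm{Gal}(F(\mu_n)/F)$ is killed by $2$. Equivalently, $w(F)$ is the greatest common divisor of the numbers $p^2-1$, for $p\ge5$ split completely in $F$. It is a multiple of $24$. It equals $24$ exactly when $F$ contains none of $\sqrt2$, $\cos(2\pi/9)$, and $\cos(2\pi/\ell)$ with $\ell\geq5$ prime.

**Theorem 1.** *Let $F/\mathbb Q$ be a finite totally real Galois extension. There is a constant $C$ such that, for every $k\equiv0\pmod 4$, the number of normalised eigenforms $f\in S_k(\mathrm{SL}_2(\mathbb Z))$ with $L(\frac12,f_F)\ne0$ is at least*
$$\frac{24}{w(F)}\dim S_k(\mathrm{SL}_2(\mathbb Z))-C.$$
*In particular, if $w(F)=24$, at most $C$ eigenforms of each such weight have $L(\frac12,f_F)=0$.*

**Corollary 2.** *Let $\tau$ be an Artin representation of $G_{\mathbb Q}$ on which complex conjugation acts trivially, and let $F$ be the field that it cuts out. The same lower bound holds for the number of $f$ such that $L(s,f\otimes\tau)$ is holomorphic and non-zero at $s=\frac12$.*

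Permutation representations give the case of non-Galois fields. If the image of $\tau$ is any perfect group, there are boundedly many exceptions in each weight. When $w(F)>24$ we fall short of the prediction: we obtain a positive proportion, but not density one. We do not estimate $C$.

What allows an arbitrary Galois group is the following case of the $p$-parity conjecture.

**Theorem 3.** *Let $f$ be a newform of weight $2$, level $N$ and trivial character, with CM by $K$. Let $F/\mathbb Q$ be totally real and Galois, with group $G$. Suppose that the primes ramified in either of $F$, $K$ split completely in the other. Let $p>5$ be a prime not dividing $N|G|$, split completely in $FK$, with $a_p(f)\not\equiv1$ modulo the chosen prime above $p$. Then for every orthogonal representation $\tau$ of $G$,*
$$(-1)^{\dim H^1_f(\mathbb Q,V_f\otimes\tau)}=\varepsilon(f\otimes\tau).$$

### 1.2. Earlier work

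For $F=\mathbb Q$, mollification gives the proportion $1/2$ on average over the weight [IS], and $1/5$ in a single weight [BF]. Recently, by working modulo $2$, Jin [Ji] showed that $L(\frac12,f)\neq0$ for every $f$ with $4\mid k$, and the preprint [Pr] bounds the number of exceptions for each fixed quadratic twist. Together these cover multiquadratic fields.

In degree four, positive proportions are known for Rankin–Selberg convolutions with a fixed form, in the level aspect [KMV] and in short intervals of weights [WW]. We know of no earlier positive proportion for an irreducible even $\tau$ of dimension at least three.

When $\tau$ is a virtual permutation representation, Theorem 3 follows from the parity theorem for Hilbert modular forms [Ne2, BKNO]. The new case is that of dihedral representations induced from a *totally real* quadratic extension, to which Heegner points do not directly apply.

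### 1.3. The argument

At a prime $p$ split in $F$, we show that the non-vanishing of $L(\frac12,f_F)$ is essentially a Zariski open condition on the big Hecke algebra. This rests on a multiplicity one statement for Banach representations of $\mathrm{PGL}_2(\mathbb Q_p)$, an automorphic counterpart of the local sign decomposition of Burungale–Kobayashi–Nakamura–Ota [BKNO].

By a theorem of Fu [Fu], the density of the vanishing locus is then the rank of an Iwasawa module, so its denominator divides $p^2-1$. The density does not depend on $p$, and this leaves very few possibilities.

It remains to find a single form that does not vanish. We construct a CM form with trivial Selmer group over $F$, by twisting in the manner of Mazur–Rubin [MR2] and using Theorem 3. We then apply Wan's converse theorem [Wan]. Finally we remove the primes of its level one at a time, in the spirit of Khare–Wintenberger [KW].

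### 1.4. Outline of the paper

Theorem 3 is proved in Section 2, and the CM form is constructed in Section 3. Section 4 concerns ranks in completed homology, and Section 5 proves the openness statement. Section 6 deduces Theorem 1.

### 1.5. Notation

For each $p$ we fix $\mathbb C\cong\overline{\mathbb Q}_p$, and we enlarge coefficient fields without comment. The cyclotomic character is $\epsilon$, with reduction $\omega$. All $L$-functions have centre $\frac12$.

Newforms over $\mathbb Q$ have even weight and trivial character. The representation $V_f$ is normalised to have determinant $\epsilon$, and $\pi_f$ is the automorphic representation. We put $W_k=\mathrm{Sym}^{k-2}\otimes\det^{1-k/2}$. By [Di, Theorem 1.2], every newform has a cuspidal base change to every totally real field.

We call $f$ *$p$-irreducible* if $V_f|_{G_{\mathbb Q_p}}$ is absolutely irreducible. A form which is not $p$-irreducible has an ordinary twist by a character of $p$-power conductor. So by Hida theory, the number of such forms of given level is bounded independently of the weight.

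## 2. Parity for even Artin twists

In this section we prove Theorem 3. The point is that, modulo $p$, the tensor product of $V_f$ with a real dihedral representation has a second factorisation. In it, the dihedral factor is induced from a CM extension.

### 2.1. Results that we quote

Let $E$ be totally real and $p>5$. Write $h(V)=\dim H^1_f(E,V)$. For a Hilbert newform $g$ of parallel weight $2$, write $\det V_g=\epsilon\xi_g$ with $\xi_g$ of finite order.

**(a)** ([MR1], [Ne2, §1], [Ne3].) Let $V,V'$ be geometric symplectic representations of $G_E$ with multiplier $\epsilon$, having the same absolutely irreducible reduction $\overline V$. Let $\mathcal L_v,\mathcal L_v'\subset H^1(E_v,\overline V)$ be the images of the integral Bloch–Kato conditions, and put $\delta_v=\dim\mathcal L_v/(\mathcal L_v\cap\mathcal L'_v)$. Then
$$h(V)-h(V')\equiv\sum_v\delta_v\pmod2,\qquad (-1)^{\delta_v}=\varepsilon_v(V)/\varepsilon_v(V')\quad(v\nmid p\infty).$$

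**(b)** ([Ne1, Theorem A].) Let $g$ have parallel weight $2$ and no CM. Let $\mathcal K/E$ be a CM extension, and $\Omega$ a finite order character of $G_{\mathcal K}$ with $(\Omega\circ\mathrm{Ver})\,\xi_g=1$. Suppose that some $\gamma\in G_E\setminus G_{\mathcal K}$ has $\xi_g(\gamma)=1$, and has eigenvalues $\lambda_1,\lambda_2$ on $V_g$ with $\lambda_1^2=1\ne\lambda_2^2$. If $L(\frac12,g\times\Omega)\ne0$, then $H^1_f(\mathcal K,V_g\otimes\Omega)=0$.

**(c)** ([Ge, §3.1].) Let $g_0$ have parallel weight $2$ and be potentially Barsotti–Tate above $p$, with $\overline V_{g_0}|_{G_{E(\mu_p)}}$ absolutely irreducible. Let $S$ be a finite set of places prime to $p$, containing all such places where $g_0$ ramifies. For each $v\in S$, choose a component of the generic fibre of the local lifting ring with determinant $\det V_{g_0}$. Then some $g$ of parallel weight $2$ has the same reduction and determinant as $g_0$, is unramified outside $S$ and $p$, and lies on the chosen components.

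**(d)** (Ratner's theorem; see [CV, §2].) If $\Gamma_1,\dots,\Gamma_n$ are pairwise non-commensurable cocompact lattices in $\mathrm{SL}_2(\mathbb Q_p)$, then the diagonal is dense in $\prod_i\Gamma_i\backslash\mathrm{SL}_2(\mathbb Q_p)$.

The next lemma is proved by the method of Vatsal and Cornut [CV]. We include the argument because we need arbitrary central characters.

**2.2. Lemma.** *Let $B/E$ be a totally definite quaternion algebra containing a CM extension $\mathcal K$. Let $P$ be a place split in $\mathcal K$ with $E_P=\mathbb Q_p$. Let $\pi$ be an infinite-dimensional automorphic representation of $B^\times$, trivial at infinity and not isomorphic to its twist by the character of $\mathcal K/E$. Let $\chi$ be a finite order Hecke character of $\mathcal K$ whose restriction to $\mathbb A_E^\times$ is inverse to the central character of $\pi$. Suppose that $\mathrm{Hom}_{\mathcal K_v^\times}(\pi_v\otimes\chi_v,\mathbb C)\ne0$ at all finite non-split $v$.*

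*Then $L(\frac12,\pi\times\chi\chi')\neq0$ for some $\chi'$ of $p$-power order which is trivial on $\mathbb A_E^\times$.*

*Proof.* For $v\ne P$, let $T_v\subset\mathcal K_v^\times$ be the preimage of the maximal compact subgroup of $\mathcal K_v^\times/E_v^\times$. Choose $0\ne\phi\in\pi$ on which each $T_v$ acts by $\chi_v^{-1}$. This is possible by hypothesis at the non-split places, and by the Kirillov model at the split ones.

Since $\pi$ is not isomorphic to its twist, $\phi$ does not vanish identically on $\widehat B^1\widehat{\mathcal K}^\times$. After translating by $\widehat{\mathcal K}^\times$, we may suppose that it is non-zero on $\widehat B^1$. Its mean there is zero. By strong approximation, it is therefore non-constant on $B_P^1=\mathrm{SL}_2(\mathbb Q_p)$.

For $b\in B_P^1$, the function $t\mapsto\chi(t)\phi(tb)$ is locally constant on
$$\mathcal G=\mathcal K^\times\backslash\widehat{\mathcal K}^\times/\widehat E^\times\textstyle\prod_{v\ne P}T_v .$$
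This group is the product of a pro-$p$ group and a finite group $\Delta$ of order prime to $p$. Let $t_1=1,t_2,\dots,t_n$ represent $\Delta$.

The torsion-free group $\bigoplus_{v\ne P}\mathcal K_v^\times/T_v$ injects into $\mathcal G$, so it meets $\Delta$ trivially. Hence $t_{i,P}/t_{j,P}\notin\mathcal K^\times E_P^\times$ for $i\ne j$.

The function $b\mapsto\phi(t_ib)$ is left invariant under $t_{i,P}^{-1}\Gamma t_{i,P}$, for a suitable $P$-arithmetic lattice $\Gamma\subset B^1$. The commensurator of $\Gamma$ in $B_P^\times$ is $B^\times E_P^\times$, so these $n$ lattices are pairwise non-commensurable.

If $\sum_i\chi(t_i)\phi(t_ib)$ vanished for all $b$, then by (d) every summand would be constant, which is false for $i=1$. So for some $b$, our function on $\mathcal G$ has a non-zero Fourier coefficient at a character of $\mathcal G/\Delta$. Waldspurger's theorem [Wal] concludes the proof. ∎

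Now assume the hypotheses of Theorem 3. Write $V_f=\mathrm{Ind}_K^{\mathbb Q}\psi$. Then
$$V_f|_{G_{\mathbb Q_p}}=\epsilon\lambda^{-1}\oplus\lambda,\qquad\lambda\text{ unramified},\quad\bar\lambda\ne1. \tag{2.1}$$
Considering inertia at $p$, we see that $\overline V_f|_{G_F}$ is absolutely irreducible. Considering ramification, we see that $F\cap K(\mu_p)=\mathbb Q$.

Let $E\subset F$, let $\mathcal K=EK$, and let $\theta:\mathrm{Gal}(F/E)\to\mathrm O_2$ be irreducible.

**2.3. Lemma.** *There are a totally odd representation $\bar r:G_E\to\mathrm{GL}_2(\overline{\mathbb F}_p)$ with dihedral projective image of order prime to $p$, and a character $\overline\Omega$ of $G_{\mathcal K}$, such that*
$$\overline V_f\otimes\bar\theta\cong\bar r\otimes\mathrm{Ind}_{\mathcal K}^E\overline\Omega,\qquad(\overline\Omega\circ\mathrm{Ver})\det\bar r=\omega .$$
*Moreover $\bar r|_{G_{E(\mu_p)}}$ is irreducible, and $\bar r$ is a sum of two characters at each finite place not split in $\mathcal K$.*

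*Proof.* Let $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Then $J^2=-1$, and $JAJ^{-1}=\det(A)A$ for $A\in\mathrm O_2$. So we may define a homomorphism $G_E\to\mathrm{PGL}_2(\overline{\mathbb F}_p)$ by sending $\gamma$ to $\bar\theta(\gamma)$ if $\gamma\in G_{\mathcal K}$, and to $\bar\theta(\gamma)J$ otherwise. By Tate's theorem it lifts to a representation $\bar r$.

Every complex conjugation $c$ has $\theta(c)=1$, so it maps to $J$. Thus $\bar r$ is totally odd.

On $G_{\mathcal K}$ we can write $\bar\psi\bar\theta=\bar r\,\overline\Omega$. Inducing gives the isomorphism, and the irreducibility follows from $F\cap K(\mu_p)=\mathbb Q$. Taking determinants, and conjugating by $c$, we find
$$\overline\Omega^2\det\bar r=\bar\psi^2\det\bar\theta,\qquad \overline\Omega^c=\overline\Omega\,\bar\psi^c\bar\psi^{-1}\det\bar\theta .$$
Hence $\overline\Omega\,\overline\Omega^c\det\bar r=\bar\psi\bar\psi^c=\omega$. This is the second identity on $G_{\mathcal K}$, and at $c$ both sides equal $-1$.

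At a non-split place, either $\theta$ and $\mathcal K$ are both unramified, or $\theta$ is locally trivial. In both cases the local projective image is cyclic. ∎

**2.4. Proposition.** *The representation $V=V_f|_{G_E}\otimes\theta$ satisfies $(-1)^{h(V)}=\varepsilon(V)$.*

*Proof.* The representation $\bar r$ comes from a theta series of weight one, hence also from a newform $g_0$ of parallel weight $2$. After twisting, we may assume that $\xi_{g_0}$ has order prime to $p$. Inertia above $p$ acts on $\bar r$ by scalars, so $g_0$ is potentially Barsotti–Tate there.

Choose a set $S_0$ of one or two places, with $|S_0|\equiv[E:\mathbb Q]\pmod2$, whose Frobenius elements are complex conjugations in the field cut out by $\bar r$, $\mathrm{Ind}\,\overline\Omega$ and $\omega$. These places are inert in $\mathcal K$, and there $\bar r\cong1\oplus\omega$.

By (c) and Lemma 2.3, there is a lift $g$ of $\bar r$, with $\xi_g=\xi_{g_0}$, which is an unramified twist of Steinberg at $S_0$ and a principal series at every other finite non-split place. In particular $g$ has no CM.

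Transfer $g$ to the totally definite algebra ramified at $S_0$, and let $\chi$ be the Teichmüller lift of $\overline\Omega$. The local hypothesis of Lemma 2.2 holds for principal series. It also holds at $S_0$, where $\pi_v$ and $\chi_v$ are trivial on $\mathcal K_v^\times$. We obtain a finite order lift $\Omega$ of $\overline\Omega$ with $L(\frac12,g\times\Omega)\ne0$.

Put $V'=V_g\otimes\mathrm{Ind}\,\Omega$. It is symplectic with multiplier $\epsilon$, it has the same reduction as $V$, and $\varepsilon(V')=1$. A Frobenius element at a place of $S_0$ satisfies the hypothesis of (b). So $h(V')=0$.

By (a), it remains to compare $V$ and $V'$ above $\infty$ and $p$. They have the same Hodge numbers, so their archimedean signs agree.

Let $v\mid p$. Both representations split locally as $A\oplus A^*(1)$, where $A$ has reduction $\bar\lambda^{\oplus2}$. By (2.1), the reductions of the two summands have $H^0=H^2=0$ and two-dimensional $H^1$.

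- For $V$, the Hodge–Tate weights of $A$ are equal, and $\mathcal L_v=H^1(E_v,\overline A{}^*(1))$.
- For $V'$, each summand has two distinct weights, so $\mathcal L'_v$ is the sum of one line from each summand.

Thus $\delta_v=1$.

On the other hand, $\varepsilon_v(A\oplus A^*(1))$ is the value at $-1$ of the determinant of the Weil–Deligne representation of $A$. For $V$ this is $1$. For $V'$ we have $\det A=\epsilon\xi$, with $\xi$ reducing to $\omega^{-1}$ on inertia, so the value is $-1$. Hence $(-1)^{\delta_v}=\varepsilon_v(V)/\varepsilon_v(V')$ also above $p$, and the proposition follows. ∎

*Proof of Theorem 3.* Both sides are multiplicative in $\tau$ and invariant under induction. By the orthogonal form of Brauer's theorem [Se], it is enough to treat $V_f|_{G_E}\otimes\theta$ for $E\subset F$ in three cases.

- If $\theta$ is irreducible dihedral, apply Proposition 2.4.
- If $\theta=\chi\oplus\chi^{-1}$, the sign is $1$. Poitou–Tate duality gives $h(V_f\otimes\chi)=h(V_f\otimes\chi^{-1})$.
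- If $\theta$ is a character of order at most $2$, apply the parity theorem to $f_E\otimes\theta$. This theorem holds for Hilbert newforms of even weight and trivial character, when $p$ is odd and totally split and the residual representation is irreducible [BKNO, §1.3]; see also [Ne2, Theorem 1.4]. ∎

## 3. A CM form with non-zero central value

Fix a totally real Galois extension $F/\mathbb Q$ with group $G$. The aim of this section is the following.

**3.1. Proposition.** *There is a newform $f$ of weight $2$ and level $q_0^2q_1^2\cdots q_s^2$ with $L(\frac12,f_F)\ne0$. Here the $q_i\ge5$ are distinct primes split completely in $F$, and $f$ is supercuspidal at $q_0$. At each other $q_i$, it is a principal series attached to a tame character whose square is ramified.*

### 3.2. Selmer groups modulo $p$

Choose $q_0\equiv-1\pmod{8\,\mathrm{disc}F}$ split completely in $F$. This is possible because $F$ is totally real. The primes ramified in $F$ then split in $K=\mathbb Q(\sqrt{-q_0})$.

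Let $\psi_0$ be a canonical Hecke character of $K$ [Gr]. Its newform $f_0$ has weight $2$, level $q_0^2$ and root number $(\frac2{q_0})=1$, and is supercuspidal at $q_0$.

Choose $p>2|G|+5$ split completely in the field generated by $F$, $\mu_{|G|}$, the Hilbert class field of $K$ and the values of $\psi_0$. Then $4p=a_p(f_0)^2+q_0b^2$ for some integer $b$, so $a_p(f_0)$ is even. As $|a_p(f_0)|<p-1$, we have $a_p(f_0)\not\equiv1\pmod p$. So (2.1) holds.

Let $\bar\rho$ be the reduction of $V_{f_0}$, which is defined over $\mathbb F_p$. For each irreducible representation $\tau$ of $G$, put $A_\tau=\bar\rho\otimes\bar\tau$. These modules are absolutely irreducible and pairwise non-isomorphic, and $A_\tau^*(1)=A_{\tau^*}$. Let $F_0$ be the extension of $F$ cut out by $\bar\rho$. It contains $K(\mu_p)$ and has degree prime to $p$ over $\mathbb Q$.

A *datum* consists of a finite set $\Sigma$ of primes split completely in $F_0$ and, for each $q\in\Sigma$, a ramified line $\ell_q$ in the plane $\mathrm{Hom}(G_{\mathbb Q_q},\mathbb F_p)$. It defines Selmer groups $S(\tau)\subset H^1(\mathbb Q,A_\tau)$ by the following local conditions:

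- $\ell_q\otimes A_\tau$ at $q\in\Sigma$;
- $H^1(\mathbb Q_p,\omega\bar\lambda^{-1}\otimes\bar\tau)$ at $p$;
- the unramified classes elsewhere.

The conditions for $\tau$ and $\tau^*$ are exact annihilators of each other. In the Greenberg–Wiles formula, $p$ contributes $\dim\tau$, the real place contributes $-\dim\tau$, and the other places contribute zero. So $\dim S(\tau)=\dim S(\tau^*)$.

**3.3. Lemma.** *There is a datum such that $\dim S(\tau)\le1$ for all orthogonal irreducible $\tau$, and $S(\tau)=0$ for all other irreducible $\tau$.*

*Proof.* Take a datum minimising $\sum_\tau\dim S(\tau)$, and suppose that the conclusion fails for $\tau$. We claim that there are $c_1\in S(\tau)$, $c_2\in S(\tau^*)$ and $\gamma\in G_{F_0}$ with
$$\langle c_1(\gamma),c_2(\gamma)\rangle\ne0. \tag{3.1}$$
If $\tau\not\cong\tau^*$, take any non-zero classes. If $\tau$ is orthogonal, take linearly independent ones. In both cases $(c_1,c_2):G_{F_0}\to A_\tau\oplus A_{\tau^*}$ is surjective. If $\tau$ is symplectic, the pairing on $A_\tau$ is symmetric. We then take $c_1=c_2\neq0$ and use the surjectivity of $c_1$.

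By the Chebotarev theorem, we may take $\gamma$ to be a Frobenius element at a prime $q\notin\Sigma$ split completely in $F_0$. Let $\iota$ generate tame inertia at $q$.

For each $\tau'$, let $S^q(\tau')$ be the Selmer group with no condition at $q$. Let $u,r:S^q(\tau')\to A_{\tau'}$ be evaluation at $\gamma$ and at $\iota$ respectively, so that $S(\tau')=\ker r$. For $z\in\mathbb F_p^\times$, adjoin $q$ to the datum with the line $\{\eta:\eta(\iota)=z\eta(\gamma)\}$. This replaces $S(\tau')$ by $\ker(r-zu)$.

The pencil $r-zu$ has its generic rank for all but at most $2\dim\tau'$ values of $z$. As $p-1>2|G|$, one $z$ works for all $\tau'$ at once. The generic rank is at least the rank of $r$, so by minimality the two are equal for every $\tau'$. This forces $u(\ker r)\subset\mathrm{im}\,r$.

Thus $c_1(\gamma)=c'(\iota)$ for some $c'\in S^q(\tau)$. The local invariants of $c'\cup c_2$ vanish away from $q$. At $q$ the invariant is a non-zero multiple of $\langle c'(\iota),c_2(\gamma)\rangle$. By (3.1), this contradicts global reciprocity. ∎

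### 3.4. Proof of Proposition 3.1

Fix a datum as in Lemma 3.3. We first realise it by a ring class character.

Call a prime *silent* if it splits completely in $FK(\mu_p)$ but not in $F_0$. At such a prime all the groups $H^1(\mathbb Q_v,A_\tau)$ vanish.

Put $S=\Sigma\cup\{p,q_0\}$. Since $\bar\rho|_{G_F}$ is absolutely irreducible, $F_0\ne FK(\mu_p)$. Also, every non-zero class in $H^1(G_{\mathbb Q,S},\omega\chi_K)$ has non-zero restriction to $G_{F_0}$. By the Chebotarev theorem there is therefore a finite set $Q$ of silent primes at which no such class is everywhere locally trivial.

By Poitou–Tate duality, $H^1(G_{\mathbb Q,S\cup Q},\chi_K)$ surjects onto $\bigoplus_{v\in S}H^1(\mathbb Q_v,\chi_K)$. Choose a class $\eta$ which is trivial at $p$ and $q_0$, and generates $\ell_q$ at each $q\in\Sigma$.

Then $\zeta_p^\eta$ is a ring class character of $K$. Let $f$ be the newform attached to $\psi_0\zeta_p^\eta$. Its level and local components are as in the proposition, and its local root numbers are those of $f_0$.

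Put $h(\tau)=\dim H^1_f(\mathbb Q,V_f\otimes\tau)$. We claim that
$$h(\tau)\le\dim S(\tau). \tag{3.2}$$
Let $T$ be the natural $\mathbb Z_p[\zeta_p]$-lattice, and put $\varpi=\zeta_p-1$. Then $H^1_f(\mathbb Q,T)/\varpi$ injects into $H^1(\mathbb Q,A_\tau)$, so it is enough to check the local conditions.

- At $p$, the unramified summand in (2.1) has torsion-free $H^1$ and zero $H^1_f$.
- At $Q$ there is nothing to check.
- At $q\in\Sigma$, the lattice is a sum of characters $\xi\equiv1\pm\varpi\eta\pmod{\varpi^2}$ whose rational $H^1$ vanishes. A cocycle therefore has the form $(\xi-1)a$ with $\varpi a$ integral, and it reduces to a multiple of $\eta$.
- At the other primes, inertia acts through a group of order prime to $p$. So $H^1(I_v,T)$ is torsion-free, while $H^1(\mathbb Q_v,T)$ is torsion. All classes are therefore unramified.

This proves (3.2).

All primes dividing the level of $f$ split completely in $F$. Hence for orthogonal $\tau$,
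$$\varepsilon(f\otimes\tau)=\varepsilon(f)^{\dim\tau}\prod_v\det\tau_v(-1)=1 .$$
By Theorem 3, $h(\tau)$ is even for such $\tau$. With Lemma 3.3 and (3.2), this gives $h(\tau)=0$ for all $\tau$. That is, $H^1_f(F,V_f)=0$.

We conclude by the following case of [Wan, Theorem 7]. Let $p\ge5$ be unramified in $F$. Let $g$ be a Hilbert newform over $F$ of parallel weight $2$ and trivial character, supercuspidal at some finite place. Suppose that $g$ has good ordinary reduction above $p$, with absolutely irreducible and $p$-distinguished residual representation. If $L(\frac12,g)=0$, then $H^1_f(F,V_g)\ne0$.

The form $g=f_F$ satisfies these hypotheses, so $L(\frac12,f_F)\neq0$. ∎

## 4. Ranks in completed homology

From now on $p\ge5$ is an arbitrary prime. In this section we express densities of eigenforms as ranks of Iwasawa modules.

Put $\mathsf K=\mathrm{PGL}_2(\mathbb Z_p)$ and $\Lambda=\mathbb Z_p[[\mathsf K]]$. Let $\mathsf K_1$ be the first congruence subgroup, and $\chi_p$ the quadratic character of $\mathbb Z_p^\times$. For a finitely generated right $\Lambda$-module $A$, put
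$$\mathrm{rk}\,A=\frac{\mathrm{rank}_{\mathbb Z_p[[\mathsf K_1]]}A}{[\mathsf K:\mathsf K_1]} .$$

**4.1. Lemma.**

1. *For even $k$, $\dim A\otimes_\Lambda W_k=k\,\mathrm{rk}\,A+O(1)$.*
2. *The number $(p^2-1)\,\mathrm{rk}\,A$ is an integer. It is even if $A\cong A\otimes(\chi_p\circ\det)$.*

*Proof.* (1) If $\mathrm{rk}\,A=0$, then already the $\mathsf K_1$-coinvariants of $A\otimes W_k$ have bounded dimension [Fu, Theorem 1.4].

The group $\mathsf K$ has no non-trivial finite normal subgroup, so $\Lambda$ is prime [AB]. Its localisation at the non-zero elements of $\mathbb Z_p[[\mathsf K_1]]$ is therefore simple Artinian. So for suitable $a,b$ with $b/a=\mathrm{rk}\,A$, there are maps $A^a\to\Lambda^b$ and $\Lambda^b\to A^a$ with cokernels of rank zero. The claim follows by right exactness.

(2) The pro-$p$ Iwahori subgroup $\mathsf I_1$ is torsion-free and has index $p^2-1$. Hence
$$(p^2-1)\,\mathrm{rk}\,A=\sum_i(-1)^i\dim\mathrm{T or}_i^{\mathbb Z_p[[\mathsf I_1]]}(A,\mathbb F_p).$$
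The right side is the dimension of a virtual representation of the diagonal torus $\mathbb F_p^\times$. In the second case, this representation is invariant under twisting by a character of order $2$, so its dimension is even. ∎

### 4.2. The module $M$

Let $N$ be prime to $p$, and let $\sigma$ be a representation of $\mathrm{PGL}_2(\mathbb Z/N)$ on a finite free $\mathbb Z_p$-module. Put $\Gamma=\mathrm{PGL}_2(\mathbb Z)$ and
$$M=H_1(\Gamma,\Lambda\otimes\sigma).$$
This is completed homology with coefficients in $\sigma$ [Em].

The group $\Gamma$ is an amalgam of finite groups of order prime to $p$. So there is an exact sequence
$$0\to M\to P_1\to P_0\to H_0\to0,$$
where the $P_i$ are finitely generated projective $\Lambda$-modules, and $H_0$ is finitely generated over $\mathbb Z_p$ with smooth action. In particular, every non-zero submodule of $M$ has positive rank.

By Lazard's comparison theorem and Whitehead's lemmas, $\mathrm{Tor}_i^\Lambda(H_0,W)=0$ for $i=1,2$ and every finite-dimensional locally algebraic $W$. Thus $M\otimes_\Lambda W=H_1(\Gamma,W\otimes\sigma)$.

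Let $\mathbb T\subset\mathrm{End}_\Lambda(M)$ be the closed subalgebra generated by the operators $T_\ell$ for $\ell\nmid Np$. It is compact. Let $\mathcal F$ be the set of newforms $f$ for which
$$m(f)=\dim(\pi_f^{p,\infty}\otimes\sigma)_{\mathrm{PGL}_2(\widehat{\mathbb Z}^p)}$$
is non-zero. The numbers $m(f)$ are bounded. Let $\mathcal F_k\subset\mathcal F$ consist of the forms of weight $k$ which are unramified at $p$.

By the Eichler–Shimura isomorphism, each $f\in\mathcal F$ defines a continuous character $t\mapsto t(f)$ of $\mathbb T$. The Eisenstein part of $M\otimes_\Lambda W_k$ has bounded dimension. So Lemma 4.1 gives, for every ideal $J\subset\mathbb T$,
$$\sum_{f\in\mathcal F_k,\ J(f)=0}m(f)=k\,\mathrm{rk}(M/JM)+O(1). \tag{4.1}$$

## 5. Toric periods in families

Put $\mathsf G=\mathrm{PGL}_2(\mathbb Q_p)$. Let $\mathsf T\subset\mathsf K$ be the unramified non-split torus of matrices $\left(\begin{smallmatrix}a&b\\ \delta b&a\end{smallmatrix}\right)$, where $\delta$ is a non-square unit. Its normaliser is $\mathsf H=\mathsf T\rtimes\langle n_0\rangle$, with $n_0=\mathrm{diag}(-1,1)$. For $s=\pm1$, a superscript $(\mathsf H,s)$ denotes the $\mathsf T$-invariant vectors on which $n_0$ acts by $s$.

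**5.1. Lemma.**

1. *Every irreducible admissible mod $p$ representation of $\mathsf G$ has finite-dimensional $\mathsf T$-invariants.*
2. *Let $\Pi$ be an absolutely irreducible, non-ordinary, admissible unitary Banach representation of $\mathsf G$. Then $\Pi$ has a lattice whose reduction satisfies $\dim\overline\Pi^{\mathsf H,s}\le1$ for both signs $s$.*

*Proof.* Write $I(\mu)=\mathrm{Ind}(\mu\otimes\mu^{-1})$. The torus $\mathsf T$ acts simply transitively on $\mathbb P^1(\mathbb Q_p)$. So $I(\mu)^{\mathsf T}$ is a line, on which $n_0$ acts by $\mu(-1)$. As characters of $\mathsf T$ have finite-dimensional $H^1$, this proves (1) for subquotients of principal series.

Let $\pi$ be supersingular. By [Br], $\pi$ is the cokernel of the injective Hecke operator $\Phi$ on $\mathrm{ind}_{\mathsf K}^{\mathsf G}\nu$, for some weight $\nu$ of dimension greater than one. Write this induction as $\bigoplus_v\nu_v$, over the vertices of the tree. For adjacent $v,v'$, the corresponding component of $\Phi$ is
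$$\nu_v\to(\nu_v)_U\cong(\nu_{v'})^{U'}\subset\nu_{v'},$$
where $U$ and $U'$ are the unipotent subgroups at $v$ and $v'$ fixing the edge. Recall that the map $\nu^{U_1}\to\nu_{U_2}$ is zero if $U_1=U_2$, and bijective otherwise.

The $\mathsf T$-orbits of vertices are represented by a ray $v_0,v_1,\dots$ fixed by $n_0$. For $n\ge1$, the stabiliser of $v_n$ acts through the unipotent subgroup fixing the inward edge. At $v_0$ we have $\dim\nu^{\mathsf T}\le1$, and $\mathsf T$ permutes the edges transitively.

Thus the $\mathsf T$-invariants and the $\mathsf T$-coinvariants of the induction each consist of one line for every $n\ge1$, and at most one line for $n=0$.

- On invariants, $\Phi$ is the injective shift $n\mapsto n+1$. Its cokernel is a line.
- On coinvariants, $\Phi$ is the surjective shift $n\mapsto n-1$. Its kernel is a line.

The element $n_0$ acts on both of these lines by the same sign, as the highest and lowest weights of $\nu$ are inverse to one another. Now $H^1(\mathsf T,-)$ is the functor of coinvariants, with the action of $n_0$ multiplied by $-1$. The long exact sequence therefore shows that $\pi^{\mathsf T}$ has dimension two, with one line of each sign. This completes (1).

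By [Pa, Theorem 1.1], $\overline\Pi^{\rm ss}$ is either irreducible and supersingular, or equal to $I(\mu)^{\rm ss}\oplus I(\mu^{-1}\omega)^{\rm ss}$. The two principal series have opposite signs. So (2) follows unless one of them is reducible, say $\mu^2=1$.

In that case there are three distinct constituents: $\mu$, $\mathrm{St}\otimes\mu$ and $I(\mu\omega)$. Since $\Pi$ is irreducible, we may choose a lattice whose reduction has socle $\mu$. By [Pa, §10.1], $\mathrm{Ext}^1_{\mathsf G}(\mathrm{St},I(\omega))=0$, and $\mathrm{Ext}^1_{\mathsf G}(\mathrm{St},1)$ is spanned by $I(1)$. So $\overline\Pi$ contains $I(\mu)$ with quotient $I(\mu\omega)$, and we conclude as before. ∎

Suppose that $f$ has weight $k$ and even conductor exponent at $p$. By Tunnell's theorem [Tu], $\pi_{f,p}^{\mathsf T}\otimes W_k^{\mathsf T}$ is a line. Let $s_p(f)$ be the sign of $n_0$ on it. For a principal series attached to $(\mu,\mu^{-1})$,
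$$s_p(f)=\mu(-1)(-1)^{k/2-1}. \tag{5.1}$$
Let $\mathcal F^s$ be the set of $f\in\mathcal F$ with even conductor exponent at $p$ and $s_p(f)=s$.

**5.2. Proposition.** *Let $p$ split completely in the totally real field $F$. Let $x\in\mathcal F^s$ be $p$-irreducible, with $L(\frac12,x_F)\ne0$. Then there is $t\in\mathbb T$ with $t(x)\neq0$, such that $L(\frac12,y_F)\neq0$ for every $y\in\mathcal F^s$ with $t(y)\ne0$.*

The proof computes one fibre of a finite Hecke module in terms of a Banach representation, and then spreads out. This device is used for patched modules in [CEG+, §4].

*Proof.* *Step 1: auxiliary fields.* By [FH, Theorem B], a cuspidal representation of $\mathrm{PGL}_2$ has quadratic twists with non-zero central value and prescribed behaviour at finitely many places, provided that the prescribed root number is $1$.

Applying this if $[F:\mathbb Q]$ is odd, we get a totally real field $E$ of even degree, equal to $F$ or quadratic over it, in which $p$ splits completely and with $L(\frac12,x_E)\ne0$.

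Next consider CM extensions $\mathcal K/E$ which are inert above $p$, and split at all other places where $x_E$ ramifies. The degree of $E$ and the conductor exponents above $p$ are even, so twisting by $\mathcal K$ preserves the root number. We may therefore choose $\mathcal K$ with $L(\frac12,x_{\mathcal K})\ne0$. It is enough to obtain $L(\frac12,y_{\mathcal K})\ne0$.

*Step 2: completed cohomology.* Let $B/E$ be the totally definite quaternion algebra split at all finite places. Embed $\mathcal K$ in $B$, and identify each $B_v^\times/E_v^\times$, for $v\mid p$, with $\mathsf G$ so that $\mathcal K_v^\times/E_v^\times=\mathsf T$. The superscript $(\mathsf H,s)$ now refers to all $v\mid p$ at once.

Choose a tame level $U^p$ at which every $y_E$, for $y\in\mathcal F$, has non-zero invariants. Put $X=B^\times\backslash\widehat B^\times/\widehat E^\times U^p$. Let $\Pi$ be the Banach space of continuous functions on $X$, and $\mathbb T_E$ its completed spherical Hecke algebra.

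Pan's local-global compatibility theorem [Pan, §3.5] gives two facts.

- The algebra $\mathbb T_E$ is semi-local. For each maximal ideal $\mathfrak m$, the representation $C(X,\mathbb F_p)[\mathfrak m]$ of $\prod_{v\mid p}\mathsf G$ has finite length.
- As $x$ is $p$-irreducible, $\Pi[x]\cong(\widehat\bigotimes_{v\mid p}\Pi_v)^{\oplus m}$ for some $m$, where the $\Pi_v$ are absolutely irreducible and non-ordinary.

The locally algebraic vectors of $\Pi$ are the classical forms [Em]. By multiplicity one, it follows that $m\le\dim(\pi_{x_E}^{p,\infty})^{U^p}$. By Lemma 5.1(2), $\dim\Pi[x]^{\mathsf H,s}\le m$. The classical vectors already fill a space of the former dimension, so
$$\Pi[x]^{\mathsf H,s}=(\pi_{x_E}^{p,\infty})^{U^p}\otimes\bigotimes_{v\mid p}\bigl(\pi_{x,p}^{\mathsf T}\otimes W_k^{\mathsf T}\bigr), \tag{5.2}$$
where $k$ is the weight of $x$.

Put $\mathcal N=\mathrm{Hom}(C(X,\mathbb Z_p)^{\mathsf H,s},\mathbb Z_p)$. By the first fact, Lemma 5.1(1) and the topological Nakayama lemma, $\mathcal N$ is a finitely generated $\mathbb T_E$-module. Its fibre at any $y\in\mathcal F$ is dual to $\Pi[y]^{\mathsf H,s}$.

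*Step 3: periods.* For $g\in(\widehat B^{p})^\times$, define $\vartheta_g\in\mathcal N$ by $\vartheta_g(\phi)=\sum_a\phi(ag)$. Here $a$ runs over the finite group
$$\mathcal K^\times\backslash\widehat{\mathcal K}^\times/\widehat E^\times\mathcal K_p^\times(\widehat{\mathcal K}^\times\cap gU^pg^{-1}).$$
On classical vectors of the shape (5.2), the algebraic component is invariant under the torus. So there $\vartheta_g(\phi)$ is a non-zero multiple of the usual toric period of $g\phi$.

At each finite place not above $p$, either $\mathcal K$ is split or $x_E$ is unramified, so a local invariant functional exists. By Waldspurger's theorem, the period is non-zero on the transfer of $x_E$ to $B$. As $\pi_{x_E}^{p,\infty}$ is irreducible, the $\vartheta_g$ separate the vectors of (5.2).

Hence the finitely generated module $\mathcal Q=\mathcal N/\sum_g\mathbb T_E\vartheta_g$ has zero fibre at $x$. It is therefore killed by some $t_E\in\mathbb T_E$ with $t_E(x_E)\ne0$.

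Let $y\in\mathcal F^s$ satisfy $t_E(y_E)\ne0$. Then the $\vartheta_g$ separate $\Pi[y]^{\mathsf H,s}$, and this space contains a non-zero classical vector. So the toric period of $y_E$ is non-zero, and $L(\frac12,y_{\mathcal K})\ne0$.

*Step 4: return to $\mathbb Q$.* Write $t_E$ as a limit of polynomials in spherical Hecke operators. The eigenvalue of such an operator on $y_E$ is a universal integral polynomial in some $T_\ell(y)$. So there are $t_n\in\mathbb T$ with $t_n(y)\to t_E(y_E)$ for all $y\in\mathcal F$. Take $t$ to be a limit point of the $t_n$. ∎

## 6. Proof of the main theorem

Let $F/\mathbb Q$ be totally real and Galois.

**6.1. Lemma.** *If $L(\frac12,f_F)\ne0$, then $L(s,f\otimes\tau)$ is holomorphic and non-zero at $\frac12$ for every representation $\tau$ of $\mathrm{Gal}(F/\mathbb Q)$.*

*Proof.* These functions are meromorphic, by Brauer induction and base change. If $F/E$ is cyclic, then $L(s,f_F)$ is the product of the entire functions $L(s,f_E\otimes\chi)$, so none of them vanishes at $\frac12$. Now apply Artin induction. ∎

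Thus Corollary 2 follows from Theorem 1. The lemma also shows that a level one form with $L(\frac12,f_F)\neq0$ has weight divisible by $4$.

For $4\mid k$, let $b_F(k)$ be the number of level one eigenforms of weight $k$ with $L(\frac12,f_F)=0$.

**6.2. Proposition.** *We have $b_F(k)=\beta(F)k+O(1)$, where $\beta(F)\in\frac1{w(F)}\mathbb Z$.*

*Proof.* Let $p\ge5$ split completely in $F$, and take $\sigma$ trivial. Let $J\subset\mathbb T$ be the ideal of elements which vanish at every $y\in\mathcal F^{-1}$ with $L(\frac12,y_F)=0$. By Proposition 5.2,
$$J(y)=0\iff L(\tfrac12,y_F)=0\qquad\text{for $p$-irreducible }y\in\mathcal F^{-1}. \tag{6.1}$$
If $4\mid k$, then $\mathcal F_k\subset\mathcal F^{-1}$ by (5.1), and all but boundedly many of its members are $p$-irreducible. So (4.1) gives the formula, with $\beta(F)=\mathrm{rk}(M/JM)$.

By Lemma 4.1, $(p^2-1)\beta(F)\in\mathbb Z$. Since $\beta(F)$ does not depend on $p$, the claim follows. ∎

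**6.3. Proposition.** *We have $\beta(F)<\frac1{12}$.*

*Proof.* Let $x$ be the form of Proposition 3.1. It is supercuspidal at $q_0$, and hence $q_0$-irreducible.

Take $p=q_0$ and $N=q_1\cdots q_s$. Let $\sigma$ be a lattice in the sum of the Galois conjugates of the tensor product of the principal series types of $x$ at $q_1,\dots,q_s$. Then $x\in\mathcal F$. Every member of $\mathcal F$ has local components of the kind described in Proposition 3.1 at $q_1,\dots,q_s$.

The element $t$ given by Proposition 5.2 is non-zero, so $tM$ has positive rank. By (4.1), for large $k$ there are $\gg k$ forms $y\in\mathcal F_k$ with $t(y)\ne0$. Choose the class of $k$ modulo $4$ so that $(-1)^{k/2-1}=s_p(x)$. Then all these forms have level $q_1^2\cdots q_s^2$ and satisfy $L(\frac12,y_F)\ne0$.

For large $k$, one of them is $q_1$-irreducible, and we may repeat the argument with $p=q_1$. After $s+1$ steps we have $\gg k$ forms of level one with non-zero central value, for all large $k$ in one class modulo $4$. By Lemma 6.1, this class is zero. As $\dim S_k(\mathrm{SL}_2(\mathbb Z))=k/12+O(1)$, the proposition follows. ∎

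These two propositions give Theorem 1 with $12$ in place of $24$. The remaining factor of $2$ comes from a quadratic twist.

**6.4. Proposition.** *If $q\equiv1\pmod4$ splits completely in $F$, then $\beta(F(\sqrt q))\in\frac2{q^2-1}\mathbb Z$.*

*Proof.* Take $p=q$ and $\sigma$ trivial, and let $J$ be as in the proof of Proposition 6.2.

The character $\chi$ of $\mathbb Q(\sqrt q)$ is even and unramified outside $q$. Multiplication by $\chi\circ\det$ on the tower of adelic quotients therefore defines an involution $j$ of $M$. It twists the action of $\mathsf K$ by $\chi_q\circ\det$, and conjugates $T_\ell$ to $\chi(\ell)T_\ell$.

Put $J'=jJj$ and $A=M/JJ'M$. Then $j$ identifies $A$ with its twist. By Lemma 4.1, $\mathrm{rk}\,A\in\frac2{q^2-1}\mathbb Z$.

Let $f$ be $q$-irreducible, of level one and weight divisible by $4$. By (5.1), both $f$ and $f\otimes\chi$ lie in $\mathcal F^{-1}$. By (6.1), the ideal $JJ'$ vanishes at $f$ exactly when
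$$L(\tfrac12,f_F)\,L(\tfrac12,(f\otimes\chi)_F)=L(\tfrac12,f_{F(\sqrt q)})$$
is zero. So (4.1) gives $\beta(F(\sqrt q))=\mathrm{rk}\,A$. ∎

*Proof of Theorem 1.* Put $w=w(F)$. Choose $q$ split completely in $F$ with $v_2(q^2-1)=v_2(w)$. As $F$ is totally real, the residue classes containing split primes are stable under negation, so we may also take $q\equiv1\pmod4$.

Put $F'=F(\sqrt q)$ and $\beta'=\beta(F')$. By Propositions 6.2 and 6.4,
$$\beta'\in\tfrac1{w(F')}\mathbb Z\cap\tfrac2{q^2-1}\mathbb Z .$$
If $\ell$ is an odd prime dividing $q^2-1$, then $F(\mu_{\ell^\infty})/F$ is unramified above $q$, and so is linearly disjoint from $F'/F$. Thus $v_\ell(w(F'))=v_\ell(w)$. It follows that $\beta'\in\frac2w\mathbb Z$.

The number $\frac1{12}$ also lies in $\frac2w\mathbb Z$, and $\beta'<\frac1{12}$ by Proposition 6.3 applied to $F'$. Therefore
$$\beta(F)\le\beta'\le\frac1{12}-\frac2w .$$
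So at least $2k/w-O(1)$ eigenforms of weight $k$ have $L(\frac12,f_F)\neq0$, as required. ∎
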